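# A linear bound for the cyclotomic level of mixed Tate motives

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

**Abstract.** Motivic multiple polylogarithms at $N$-th roots of unity span a Hopf subalgebra of the Hopf algebra of mixed Tate motives over $\mathbb Q(\mu_N)$. In general it is much smaller than the natural upper bound. We show that in every depth this bound is attained once the level is multiplied by a constant. The constant depends on the depth and on a finite set of primes, but neither on $N$ nor on the weight.

**1. The cyclotomic Hopf algebra.** Let $F$ be a number field and $\mathcal U\subset F^*\otimes\mathbb Q$ a subspace. Denote by $\mathcal A(F,\mathcal U)$ the Hopf algebra of framed mixed Tate motives over $F$ with Kummer classes in $\mathcal U$ [DG]. It is the largest graded subcoalgebra of $\mathcal A(F,F^*\otimes\mathbb Q)$ with weight one part $\mathcal U$. It is cofree, and its space of primitive elements is
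$$\mathcal U\oplus\bigoplus_{n\ge2}K_{2n-1}(F)\otimes\mathbb Q .$$
These algebras embed in one another as $F$ and $\mathcal U$ grow.

Let $C_\bullet$ be the coradical filtration. The weight $w$ part lies in $C_w$. More generally, $C_m$ contains the matrix elements of any motive having a filtration with $m+1$ semisimple quotients.

Let $\mathcal U_N$ be the span of the classes of $1-\zeta$ for $1\ne\zeta\in\mu_N$, and put $\mathcal A(N)=\mathcal A(\mathbb Q(\mu_N),\mathcal U_N)$. For $a_j\in\mu_N$ and $k_j\geq 0$ consider the motivic iterated integral
$$I(a_1,\dots,a_m;k_1,\dots,k_m)=I^{\mathcal M}(0;a_1,0^{k_1},\dots,a_m,0^{k_m};1)$$
of level $N$ and depth $m$. These integrals span the cyclotomic Hopf algebra $\mathcal Z(\mu_N)$. We write $F_m\mathcal Z(\mu_N)$ for the span of those of depth $\le m$.

Goncharov [G] proved that the motivic Galois group acts on $\pi_1(\mathbb G_m-\mu_N)$ through $\mathbb G_m\ltimes\operatorname{Spec}\mathcal Z(\mu_N)$. He bounded $\mathcal Z(\mu_N)$ from above by the motivic double shuffle relations and by an inclusion which, in the form given in [DG], reads
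$$\mathcal Z(\mu_N)\subset\mathcal A(N).$$
His matching lower bounds concern depth $\le3$, at level one and in the weight $=$ depth part at prime level.

The inclusion is an equality for $N=1$ by Brown [B], for $N=2,3,4,8$ by Deligne [D], and for all powers of $2$ and of $3$ by Hirose [H]. It is strict for primes $N\ge5$, already in weight two [G1]. Kupers, Rudenko and Sierra [KRS] showed that multiple polylogarithms generate all mixed Tate motives over a number field, with arguments that are arbitrary elements of the field.

**2. The main theorem.** Let $S$ be a finite nonempty set of primes. Call a root of unity *$S$-regular* if its order is divisible by a prime of $S$. Let $\mathcal U(N,S)$ be the span of the classes of $1-\zeta$ for $S$-regular $\zeta\in\mu_N$, and put
$$\mathcal A(N,S)=\mathcal A(\mathbb Q(\mu_N),\mathcal U(N,S)).$$

**Theorem 1.1.** *For every $m$ and $S$ there is an integer $c=c(m,S)\geq 1$ such that, for all $N$ and in all weights,*
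$$C_m\mathcal A(N,S)\subset F_m\mathcal Z(\mu_{cN}).$$

**Corollary 1.2.** *a) For every $w$ and $S$ there is $c$ such that, whenever all prime factors of $N$ lie in $S$,*
$$\mathcal A_w(N)\subset\mathcal Z_w(\mu_{cN})\subset\mathcal A_w(cN).$$

*b) For every $m$ there is $c$ such that $C_m\mathcal A(\mathbb Q(\mu_N),0)\subset F_m\mathcal Z(\mu_{cN})$ for all $N$.*

*c) For every $m$ and $S$ there is $c$ with the following property. If $N$ is prime to $S$, and $S\cup\{-1\}$ generates $(\mathbb Z/N)^*$, then*
$$C_m\mathcal A\big(\mathbb Q(\mu_N),\mathbb Z[\mu_N]^*\otimes\mathbb Q\big)\subset F_m\mathcal Z(\mu_{cN}).$$

For example, if $2$ is a primitive root modulo a prime $p$, then all framed mixed Tate motives of weight $w$ over $\mathbb Z[\mu_p]$ come from level $c_wp$. Part a) implies in particular that every framed mixed Tate motive over $\mathbb Q$, or over the integers of an abelian field, is cyclotomic of some level.

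**3. The depth graded version.** Put $\langle a;k\rangle=I(a;k)$. These elements are primitive. Let $\mathcal P(N,S)$ be their span for $S$-regular $a\in\mu_N$ and $k\geq0$.

The iterated reduced coproduct embeds $C_m/C_{m-1}$ in the $m$-th tensor power of the primitive elements. We call the image of an element its *symbol*. An integral of depth $m$ lies in $C_m$. We call it *$S$-regular* if all $a_i$ and all $a_i/a_j$, $i\ne j$, are $S$-regular.

**Theorem 1.3.** *For every $m$ and $S$ there are a finite set $S'\supset S$ and an integer $c$ such that, for all $N$, the span of the symbols of $S'$-regular integrals of depth $m$ and level $cN$ contains $\mathcal P(N,S)^{\otimes m}$.*

**4. The limits of the theorem.** A bound linear in $N$ is the best possible, since $\mathcal Z(\mu_{N'})$ is defined over $\mathbb Q(\mu_{N'})$. The set $S$ cannot be removed either.

**Proposition 1.4.** *For every $c$ and every prime $p\equiv1\pmod{8c}$ one has $\mathcal A_2(p)\not\subset\mathcal Z_2(\mu_{cp})$.*

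We do not make $c$ explicit, and we do not know whether it can be chosen independently of $m$. Nor do we determine the levels $N$ for which $\mathcal Z(\mu_N)=\mathcal A(N)$.

**5. The method.** Section 2 describes symbols by configurations of lines in $\mathbb Q^m$. The obstructions to realizing a given symbol then lie in the homology of $GL_k(\mathbb Q)$, $k\le m$, with coefficients built from logarithmic forms and Schwartz functions. Section 3 proves a vanishing theorem for such coefficients. Section 4 makes it uniform in the level and the weight, and this produces the constant $c$.

The description of depth graded polylogarithms by lines and symmetric powers is due to Charlton, Radchenko and Rudenko [CRR]. They relate it to the Koszul property of the Steinberg module, found in [MNP]. The plan of combining Koszul duality with automorphic vanishing appears in [KRS]. Our use of Franke's filtration follows Blasius, Franke and Grunewald [BFG].

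## 2 Symbols and configurations of lines

**1. Depth one.** The element $\langle a;0\rangle$ is the class of $1-a$, and $\langle1;0\rangle=0$. By [DG, Theorem 6.8], the $\langle a;k\rangle$ with $a\in\mu_N$ span the primitive elements of $\mathcal A(N)$. The remaining relations among them are generated by
$$\langle a;k\rangle=(-1)^k\langle a^{-1};k\rangle,\qquad \langle a^M;k\rangle=M^k\sum_{b\in\mu_M}\langle ab;k\rangle, \tag{1}$$
where $M\mid N$ and $(a^M,k)\ne(1,0)$.

**2. The symbol of an iterated integral.** Put
$$I(a_1,\dots,a_m|y_1,\dots,y_m)=\sum_k I(a;k)\prod_j(y_1+\dots+y_j)^{k_j}.$$
Goncharov's coproduct formula [G2] shows that the coefficients lie in $C_m$. For $m\geq2$ it gives the following reduced coproduct, modulo terms whose left factor lies in $C_{m-2}$ (see [H, Section 2], where the factors are written in the opposite order):
$$\begin{aligned}&\sum_{j=1}^m I(\dots\hat a_j\dots|\dots,y_j+y_{j+1},\dots)\otimes I(a_j/a_{j+1}|y_j)\\ &\qquad-\sum_{j=2}^m I(\dots\hat a_j\dots|\dots,y_{j-1}+y_j,\dots)\otimes I(a_j/a_{j-1}|y_j).\end{aligned}\tag{2}$$
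Here $a_{m+1}=1$. In the term $j=m$ of the first sum, $y_m$ is simply omitted from the left factor.

Let $V$ be a $\mathbb Q$-vector space of dimension $m$. A *word* is an ordered decomposition $[l_1|\dots|l_m]$ of $V$ into lines. Write $[v]$ for the line spanned by $v$. For a basis $u$ of $V$ define a combination of words by $s(u_1)=[u_1]$ and
$$s(u_1,\dots,u_m)=\sum_{j=1}^m s(\dots\hat u_j\dots)[u_j-u_{j+1}]-\sum_{j=2}^m s(\dots\hat u_j\dots)[u_j-u_{j-1}], \tag{3}$$
where $u_{m+1}=0$.

**3. Evaluation.** Let $X(V)=\operatorname{Hom}(V,\mathbb A_f)$, and let $\mathcal S(V)$ be the space of locally constant functions of compact support on $X(V)$. The group $GL(V)$ acts by $(g\varphi)(x)=\varphi(x\circ g)$. For a lattice $L$ put $L^\vee=\operatorname{Hom}(L,\widehat{\mathbb Z})$. Let $\mathbf e:\mathbb A_f/\widehat{\mathbb Z}=\mathbb Q/\mathbb Z\to\mu_\infty$ be the exponential map.

For a line $l=[v]$ and $a\notin\widehat{\mathbb Z}$ set
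$$\operatorname{ev}_l\big(\mathbf 1_{\{x(v)\in a+\widehat{\mathbb Z}\}}\otimes v^k\big)=k!\,\langle\mathbf e(a);k\rangle .$$
By (1), this defines a linear map on $\{\varphi\in\mathcal S(l):\varphi(0)=0\}\otimes\operatorname{Sym}l$ which is independent of $v$.

A word identifies $\mathcal S(V)\otimes\operatorname{Sym}V$ with $\bigotimes_j\mathcal S(l_j)\otimes\operatorname{Sym}l_j$. We put $\operatorname{ev}=\bigotimes_j\operatorname{ev}_{l_j}$. It is defined on $[l_1|\dots|l_m]\otimes\varphi\otimes P$ whenever $\varphi$ vanishes on all the subspaces $x|_{l_j}=0$, and it is $GL(V)$-invariant.

**Lemma 2.1.** *Let $\Lambda=\bigoplus\mathbb Zu_j$, $B=x+\Lambda^\vee$ and $a_j=\mathbf e(x(u_j))$. Suppose that $1,a_1,\dots,a_m$ are distinct. Then for $P\in\operatorname{Sym}V$ the tensor $\operatorname{ev}(s(u)\otimes\mathbf 1_B\otimes P)$ is the symbol of a linear combination of the integrals $I(a_1,\dots,a_m;k)$.*

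**Proof.** Regard $I(a|y)$ as a power series in $\tau=\sum y_ju_j\in V$. Each term of (3) replaces $u$ by another basis of $\Lambda$. The variables in the corresponding term of (2) are the coordinates of $\tau$ in that basis.

By induction, the symbol of $I(a|y)$ is obtained from $s(u)$ by replacing each vector $v$ by $I(\mathbf e(x(v))|\tau_v)$, where $\tau_v$ is the corresponding coordinate. Apply the differential operator $P$ and set $\tau=0$. ∎

**4. Arrangements.** Let $\mathcal L$ be a set of lines in $V$. The forms $d\log v$, $[v]\in\mathcal L$, generate the Orlik–Solomon algebra
$$A(\mathcal L)=\bigoplus_{W\subset V}A_W(\mathcal L).$$
Here $A_W(\mathcal L)$ is spanned by the products $d\log v_1\wedge\dots\wedge d\log v_k$ in which the $v_i$ form a basis of $W$.

Let $H_W(\mathcal L)$ be the space of combinations of words of $W$ with letters in $\mathcal L$ which are *integrable*, that is, killed by taking the wedge product of any two adjacent letters. The element $s(u)$ is integrable, because (3) is the differential equation of $I(\infty;u_1,\dots,u_m;0)$; see also [CRR].

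We use two standard facts about a finite set $\mathcal L$.

**(O)** If $\mathcal L\neq\emptyset$, then $A(\mathcal L)$ is acyclic for the derivation sending every $d\log v$ to $1$ [OT].

**(K)** If $\mathcal L$ is supersolvable, then $A(\mathcal L)$ is Koszul [SY]. Taking the part of the Koszul complex of degree $m$ whose letters span $V$, we get an exact sequence
$$0\to T_0(\mathcal L)\to\dots\to T_m(\mathcal L)\to0,\qquad T_k(\mathcal L)=\bigoplus_{\substack{V=V'\oplus V''\\ \dim V''=k}}H_{V'}(\mathcal L)\otimes A_{V''}(\mathcal L).$$
The first differential is the inclusion of $T_0=H_V$ into $T_1$.

Define a *completion* of a finite set $\mathcal L$ by induction on the dimension of its span. The empty set is its own completion. Otherwise choose a linear form $\xi$ which vanishes on no line of $\mathcal L$, and normalize $u_l\in l$ by $\xi(u_l)=1$. Adjoin to $\mathcal L$ a completion $\mathcal M'$ of the set of lines $[u_l-u_{l'}]$, $l\neq l'$.

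A completion is supersolvable. Indeed, $\mathcal M'$ has corank one in it, and any two lines of $\mathcal L$ span a plane containing a line of $\mathcal M'$.

**Lemma 2.2.** *a) If no line of $\mathcal L$ lies in a subspace $K$, then $\mathcal L$ has a completion with the same property.*

*b) Let $\mathcal M=\mathcal L\cup\mathcal M'$ be a completion. Then $H_V(\mathcal L)$ is contained in the span of the elements $s(u_{l_1},\dots,u_{l_m})$, $l_j\in\mathcal L$. All their letters lie in $\mathcal M$.*

**Proof.** a) Each intersection $K\cap(l+l')$ has dimension at most one. Choose $\xi$ to be nonzero also on those which are lines. Then $u_l-u_{l'}\notin K$, and we use induction.

b) Write $h=\sum c(l)[l_1|\dots|l_m]$ and put $h'=h-\sum c(l)\,s(u_{l_1},\dots,u_{l_m})$. By (3), every word of $s(u)$ begins with a letter of $\mathcal L$. Moreover, the only word of $s(u)$ with all its letters in $\mathcal L$ is $[u_1|\dots|u_m]$. So $h'$ contains no word with all letters in $\mathcal L$, and no word beginning with a letter of $\mathcal M'$.

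Since $h'$ is integrable, it is a linear form on the quadratic dual of $A(\mathcal M)$. This algebra has generators $t_l$ and relations $[t_l,\sum_{l'\subset W}t_{l'}]=0$, for planes $W\supset l$.

A plane containing $l\in\mathcal L$ contains at most one line of $\mathcal M'$. So the relations allow us to move letters of $\mathcal M'$ to the left, modulo monomials with fewer such letters. Hence the algebra is spanned by monomials on which $h'$ vanishes, and $h'=0$. ∎

## 3 A vanishing theorem

**1. The statement.** Fix a lattice $L\subset V$ and a finite set $S$ of primes with $|S|\ge2m$. Put $R=\mathbb Z[1/S]$ and $\Gamma(V)=GL(L\otimes R)$. A subscript $p$ or $S$ denotes the component at $p$ or at $S$. A superscript $S$ denotes the component away from $S$.

For a subspace $W\ne0$, let $\mathcal F(W;V)$ be the space of locally constant functions $\varphi$ of compact support on $X(V)$ such that
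$$\varphi(x)\in A_W(\{l:\ x_S|_l\ne0\})\quad\text{for all }x.$$
Put $\mathcal F(V)=\mathcal F(V;V)$. Let $M(W;V)\subset\mathcal S(V)$ consist of the functions vanishing where $x_S|_W=0$.

Applying (O) on small compact open sets, we get an exact sequence
$$0\to\mathcal F(W;V)\to\bigoplus_{\substack{W'\subset W\\ \operatorname{codim}W'=1}}\mathcal F(W';V)\to\dots\to\bigoplus_{\substack{W'\subset W\\ \dim W'=1}}\mathcal F(W';V)\to M(W;V)\to0. \tag{4}$$

**Theorem 3.1.** *For all $d\ge0$ and $q\le m-2$ one has $H_q(\Gamma(V),\mathcal F(V)\otimes\operatorname{Sym}^dV)=0$.*

In this section we extend scalars to $\mathbb C$.

**2. Franke's filtration.** Let $G=GL_m$ and $K^S=G(\widehat{\mathbb Z}^S)$. Consider the following data:

- an irreducible algebraic representation $E$ of degree $d$, possibly twisted by $\operatorname{sgn}\det$;
- a finite dimensional smooth representation $\Omega$ of $K^S$;
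- a smooth representation $B$ of $G_S$.

Let $C^\bullet$ be the de Rham complex of the tower of locally symmetric spaces of $G$ with coefficients in $E^*$. As in [BFG], the dual of $H_*(\Gamma(V),B\otimes\Omega\otimes E)$ is
$$\operatorname{Ext}^*_{G_S}\big(B,\operatorname{Hom}_{K^S}(\Omega,C^\bullet)\big).$$

By Franke [F, Theorems 14, 18, 19], $C^\bullet$ is quasi-isomorphic to a complex with a finite filtration, with the following property. The cohomology of each graded piece is admissible, and is a direct summand of a sum of modules
$$\operatorname{Ind}_{P(\mathbb A_f)}^{G(\mathbb A_f)}\tau_f\ \otimes\ H^{\bullet-\ell}\Big(\bigoplus_j\mathfrak{sl}_{m_j},\prod_jO(m_j);\ \tau_\infty\otimes E_P^*\Big). \tag{5}$$
The notation is as follows.

- $P$ is block upper triangular, with blocks of sizes $m_1,\dots,m_r$. The induction is unnormalized.
- $\tau=\bigotimes\tau_j$, where $\tau_j=\pi_j|\det|^{e_j}$, the $e_j$ are real, and the $\pi_j$ are unitary discrete automorphic representations.
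- $E_P$ is an irreducible constituent of $H_\ell(\mathfrak n_P,E)$. The positive scalars of each block act trivially on $\tau_\infty\otimes E_P^*$.
- The inducing parameter lies in the closed positive chamber. Together with the central character this gives
$$e_j-e_{j+1}\ge\frac{m_j+m_{j+1}}2,\qquad\sum_jm_je_j=d. \tag{6}$$

The groups Ext with values in an admissible module are dual to homology groups of $G_S$, so the Künneth formula applies to them. It gives the following.

**(V)** *If $B=\bigotimes_{p\in S} B_p$ and $\operatorname{Hom}_{G_p}(B_p,\operatorname{Ind}\tau_p)=0$ for all $p\in S$, then $\operatorname{Ext}^a_{G_S}(B,\operatorname{Ind}\tau_S)=0$ for $a<|S|$.*

**Lemma 3.2.** *Let $m\ge2$ and $d\ge0$. Suppose that $\operatorname{Hom}_{G_p}(\mathcal S_p(V),\operatorname{Ind}\tau_p)\ne0$ for some $p$. Then, for a unitary Hecke character $\psi$, either*

*a) $r=1$ and $\tau=\psi\circ\det$; or*

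*b) $r=2$, $m_1=1$ and $\tau_2=(\psi\circ\det)|\det|^{-1}$.*

**Proof.** Filter $\mathcal S_p(V)$ by the first block $V_i$ on which $x$ is nonzero. The unipotent radical of $P$ acts transitively on the later coordinates of $x$. So its coinvariants have as graded pieces the trivial module and the modules
$$1\otimes\dots\otimes1\otimes C_c^\infty(X_p(V_i)-0)\otimes|\det|^{-1}\otimes\dots\otimes|\det|^{-1}.$$
By Frobenius reciprocity, $\tau_p$ is a quotient of one of these.

If $\tau_p$ is trivial, then $r=1$ by (6). Otherwise $e_j=0$ for $j<i$ and $e_j=-1$ for $j>i$. If $i>1$, then $e_1=0$ and all other $e_j$ are negative, which contradicts $d\ge0$. So $i=1$, and (6) gives $r\le2$. Moreover $e_1\ge0$, with $e_1>0$ if $r=2$.

Suppose that $n=m_1\ge2$. The module $C_c^\infty(X_p(V_1)-0)$ is induced from the trivial representation of $GL_{n-1}$ and the regular representation of $GL_1$. Hence the cuspidal support of $\tau_{1,p}$ consists of the characters
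$$|\cdot|^{j-(n+1)/2},\qquad 1\le j\le n-1, \tag{7}$$
and one more character.

The exponents of a unitary representation of $GL_n(\mathbb Q_p)$ have absolute value at most $(n-1)/2$ [T]. Applying this to $\pi_{1,p}$ gives $e_1=0$, and so $r=1$. Since $\tau_p$ is now Hermitian, the remaining character is $|\cdot|^{(n-1)/2}$. In particular the central character of $\tau_p$ is unramified.

The $\mathbb Z_p^*$-invariant functions in $\mathcal S_p(V)$ are spanned by indicator functions of lattices. So $\tau_p$ is spherical, and therefore trivial.

Finally, by strong approximation, a discrete automorphic representation with a one dimensional local component is one dimensional. This gives a) and b). ∎

We also need the following observation.

**(R)** *Let $B$ be $1$ or $\mathcal S_S(V)$, and let $\Omega\subset\mathcal S^S(V)$. Suppose that on a block of size at least two, $\tau$ is a twist of $\psi\circ\det$ by a real power of $|\det|$. If (5) contributes to the homology, then $\psi=1$.*

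Indeed, if $\psi$ is ramified at a prime of $S$, the two modules lie in different Bernstein components, by (7). If it is ramified at $q\notin S$, then $\operatorname{Hom}_{K^S}(\Omega,\operatorname{Ind}\tau^S)=0$, because for $n\ge2$ the stabilizer of any vector in $GL_n(\mathbb Z_q)$ contains elements of every determinant. So $\psi$ is unramified, and the condition on $\tau_\infty$ makes it trivial.

Recall also that
$$H^b(\mathfrak{sl}_k,O(k);\operatorname{sgn})=0\quad\text{for }b<k. \tag{8}$$
This group is the anti-invariant part of $H^b(SU(k)/SO(k))$. That part is zero for odd $k$, and consists of the multiples of the Euler class for even $k$.

We use Kostant's theorem [K] in the following form. Let $W\subset V$ have codimension $k$, and let $\mathfrak n=\operatorname{Hom}(V/W,W)$. Then exactly one constituent of $H_*(\mathfrak n,\operatorname{Sym}^dV)$ has $GL(V/W)$ acting by $\det^{-1}$, namely
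$$\operatorname{Sym}^{d+k}W\otimes\det(V/W)^{-1}\subset H_k(\mathfrak n,\operatorname{Sym}^dV). \tag{9}$$

**Proposition 3.3.** *a) If $m\ge3$ and $q\le2m-3$, then $H_q(\Gamma(V),M(V;V)\otimes\operatorname{Sym}^dV)=0$.*

*b) Let $\dim Y=k$ with $1\le k\le m$, and let $E$ be an irreducible algebraic representation of $GL(Y)$. Then $H_q(\Gamma(Y),\mathcal S^S(Y)\otimes E\otimes\operatorname{sgn})$ vanishes for $q<k-1$. If $E$ is nontrivial, it vanishes for $q<|S|$.*

**Proof.** a) We have $M(V;V)=M_S\otimes\mathcal S^S(V)$, where $M_S$ is the kernel of the evaluation at zero $\mathcal S_S(V)\to1$. By (V), applied to $\mathcal S_S(V)$ and to $1$, the modules (5) not listed in Lemma 3.2 contribute only in degrees $\ge|S|-1$.

Consider type a). The module $M_S$ has a filtration each of whose quotients has a tensor factor $C_c^\infty(X_p(V)-0)$. By Shapiro's lemma, the homology of $G_p$ with coefficients in this factor, twisted by a unitary character, is the homology of the mirabolic subgroup with coefficients in a non-unitary character. It vanishes, because the centre of $GL_{m-1}$ acts nontrivially. So type a) contributes nothing. This holds for all $m\geq 2$.

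In type b) we have $\psi=1$ by (R). Then $GL_{m-1}$ acts on $E_P$ by $\det^{-1}$, so $\ell=m-1$ by (9). It acts on $\tau_\infty\otimes E_P^*$ by the sign character. By (8), the contribution begins in degree $\ge2m-2$.

b) For $k=1$ and nontrivial $E$, any $p\in S$ acts with eigenvalues of absolute value different from $1$, so the homology vanishes.

Let $k\ge2$ and take $B=1$. If $\operatorname{Hom}_{G_p}(1,\operatorname{Ind}\tau_p)\ne0$, then all $e_j$ vanish. So $r=1$ and $\tau=\psi\circ\det$. This contributes only if $E$ is trivial and, by (R), $\psi=1$. Now use (V) and (8). ∎

**3. Parabolic subgroups.**

**Proposition 3.4.** *Assume Theorem 3.1 in dimensions less than $m$. Let $W\subset V$ have codimension $k$, where $1\le k\le m-1$, and let $P\subset\Gamma(V)$ be its stabilizer. Then*
$$H_q(P,\mathcal F(W;V)\otimes\operatorname{Sym}^dV)=0\quad\text{for }q\le m+k-3.$$

**Proof.** Put $Y=V/W$. Write $P=U\rtimes(\Gamma(W)\times\Gamma(Y))$, where $U$ is the unipotent radical.

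The group $U$ is a union of lattices. Each of them acts on our spaces of functions locally through finite quotients, and acts on $\operatorname{Sym}^dV$ unipotently. Hence, for such a space of functions $\mathcal G$,
$$H_b(U,\mathcal G\otimes\operatorname{Sym}^dV)=\mathcal G_U\otimes H_b(\mathfrak n,\operatorname{Sym}^dV).$$

Stratify $X(W)$ by the set $T=\{p\in S:\ x_p|_W\ne0\}$. This filters $\mathcal F(W)$, with graded pieces $\mathcal F_T(W)$ indexed by the nonempty subsets $T\subset S$. It filters $\mathcal F(W;V)$ in the same way.

The group $U$ is dense in the product of its local completions. At $p\in T$ the completion acts transitively on the fibres of $X_p(V)\to X_p(W)$, and at $p\in S-T$ it acts trivially. Away from $S$ the groups are compact, so coinvariants are direct summands. Therefore the $U$-coinvariants of the $T$-th piece are a direct summand of
$$\mathcal F_T(W)\otimes\bigotimes_{p\in T}|\det\nolimits_Y|_p^{-1}\otimes\bigotimes_{p\in S-T}\mathcal S_p(Y)\otimes\mathcal S^S(Y). \tag{10}$$

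Let $E_W\otimes E_Y$ be a constituent of $H_b(\mathfrak n,\operatorname{Sym}^dV)$, and let $\alpha\ge0$ be the degree of $E_W$. We consider the homology of $\Gamma(W)\times\Gamma(Y)$ with coefficients in the tensor product of (10) and $E_W\otimes E_Y$. It vanishes if $z-1$ is invertible for some central element $z$.

*Case $\alpha=0$.* Then $b=0$ and $E_Y=\operatorname{Sym}^dY$. Choose $p\in T$. The scalar $p$ on $Y$ acts as $p^{k+d}$ times an operator of locally finite order. So the homology vanishes.

*Case $\alpha>0$, $T\ne S$.* Choose $p\in S-T$. The scalar $p$ on $W$ acts as $p^\alpha$ times an operator of locally finite order. So the homology vanishes again. The same argument shows that $\mathcal F_S(W)\otimes E_W$ and $\mathcal F(W)\otimes E_W$ have the same $\Gamma(W)$-homology.

*Case $\alpha>0$, $T=S$.* On $\Gamma(Y)$ we have $\prod_{p\in S}|\det|_p^{-1}=\det\cdot\operatorname{sgn}$. By Proposition 3.3 b), only $E_Y=\det^{-1}$ contributes in degrees less than $|S|$. By (9), we then have $b=k$ and $E_W=\operatorname{Sym}^{d+k}W$. By Proposition 3.3 b) and the induction hypothesis, the total degree is at least
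$$k+(k-1)+(m-k-1)=m+k-2.\qquad∎$$

**4. Proof of Theorem 3.1.** We use induction on $m$. For $m=1$ there is nothing to prove. Take $W=V$ in (4).

For $m\geq3$ it suffices to show that, for $1\le k\le m$, the $k$-th term after $\mathcal F(V)$, tensored with $\operatorname{Sym}^dV$, has no homology in degrees $\le m+k-3$. For $k<m$ this follows from Shapiro's lemma and Proposition 3.4. For $k=m$ it is Proposition 3.3 a).

Let $m=2$, and let $P$ be the stabilizer of a line $l$. Put $E=\operatorname{Sym}^dV$. Proposition 3.4 gives $H_0(P,M(l;V)\otimes E)=0$. It remains to show that
$$H_1(P,M(l;V)\otimes E)\to H_1(\Gamma(V),M(V;V)\otimes E)$$
is surjective.

We work with one summand $\Omega$ of $\mathcal S^S(V)$. Let $\Pi^j$ be the cohomology of $\operatorname{Hom}_{K^S}(\Omega,C^\bullet)$. The module $\Pi^0$ is a sum of characters, so $\operatorname{Ext}^*(M_S,\Pi^0)=0$, as in the proof of Proposition 3.3. Hence a linear form on the target is a $G_S$-map $f:M_S\to\Pi^1$.

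Restriction to the cusps is a map $\Pi^1\to\operatorname{Ind}\Pi^1_\partial$ whose kernel is the cuspidal cohomology. By Lemma 3.2 and (V), there is no nonzero map from $M_S$ to this kernel. So if $f\neq0$, the associated Borel equivariant map $f_\partial:M_S\to\Pi^1_\partial$ is nonzero.

Suppose that the linear form vanishes on the source. Then $f_\partial$ factors through functions on the locus $x_S|_l=0$. Take $p\in S$. The element $\operatorname{diag}(p,1)\in G_p$ acts trivially on such functions. On the other hand, $\Pi^1_\partial$ is built from $H^1(\mathfrak n,E^*)$, on which the scalars on $l$ act with degree $-(d+1)$. So the eigenvalues of $\operatorname{diag}(p,1)$ on $\Pi^1_\partial$ have absolute value different from $1$. Thus $f_\partial=0$, and hence $f=0$. ∎

## 4 Uniformity in the level and the weight

**1. Bounded families.** Fix an arbitrary family of pairs $(N_i,d_i)$, $i\in I$. A *$(c,N)$-box* is a coset of $cNL^\vee$ contained in $c^{-1}L^\vee$. For a finite set of lines $\mathcal L$, a finite set of primes $S$ and a box $B$, put
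$$\mathcal L(B)=\{l\in\mathcal L:\ x_S|_l\ne0\text{ for all }x\in B\}.$$
If $v$ generates $l\cap L$ and $x\in B$, this condition means that $x(v)_S\notin cN\mathbb Z_S$.

Let $\Phi$ be one of the functors $A_W$, $H_W$, $T_k$. Define
$$\Phi^\flat_S=\bigcup_{c,\mathcal L}\ \prod_{i\in I}\ \bigoplus_{(c,N_i)\text{-boxes }B}\Phi(\mathcal L(B))\otimes\operatorname{Sym}^{d_i}V,\qquad\Phi^\flat=\bigcup_S\Phi^\flat_S .$$
Its elements are sequences of functions on $X(V)$ for which the same $c$ and $\mathcal L$ serve for all $i$. The definition does not depend on $L$. Bounded families of ordinary Schwartz functions are defined in the same way.

**Proposition 4.1.** *For every family, $H_q(GL(V),A_V^\flat)=0$ for $q\le m-2$.*

**Proof.** It suffices to treat $\Gamma(V)$ and $A^\flat_{V,S}$ for $|S|\ge2m$. Take $c$ divisible by all primes of $S$. Define a projector $e_{c,i}$ as follows.

- At $p\in S$ it averages over the scalars $1+cN_i\mathbb Z_p$.
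- Away from $S$ it projects onto the functions supported on $c^{-1}L^\vee$ and invariant under $cN_iL^\vee$.

It commutes with $\Gamma(V)$ and acts on the sequence (4). Let $\mathcal G$ be one of our spaces of functions, stable under a parabolic subgroup $P\subset\Gamma(V)$, and let $\mathcal G^\flat$ be the corresponding module of bounded families. There is a natural map
$$H_*(P,\mathcal G^\flat)\to\varinjlim_c\ \prod_iH_*\big(P,\ e_{c,i}\mathcal G\otimes\operatorname{Sym}^{d_i}V\big). \tag{11}$$
We show that it is an isomorphism for $\mathcal G=\mathcal F(W;V)$, whenever $P$ is the stabilizer of a flag with smallest member $W$. For $W=V$ the right hand side vanishes in degrees $\le m-2$ by Theorem 3.1, so this will prove the proposition.

*Reduction to Schwartz functions.* The sequence (4) is exact box by box, so it remains exact for bounded families. By Shapiro's lemma and induction on $\dim W$, it suffices to treat $\mathcal G=M(W;V)$. This is the kernel of the restriction map $\mathcal S(V)\to\mathcal S_S(V/W)\otimes\mathcal S^S(V)$, which is also surjective on bounded families. So we may assume that
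$$\mathcal G=\mathcal S_S(Y)\otimes\mathcal S^S(V),\qquad Y=V\ \text{ or }\ Y=V/W.$$
If $Y=0$, then $P=\Gamma(V)$ is of type $FP_\infty$ [BS]. Its homology commutes with products, and we are done. Assume $Y\ne0$.

*The building.* Let $p\in S$ and $n\ge1$. For a simplex $\sigma$ of the reduced building of $GL(Y_p)$, let $U^{(n)}_\sigma$ be the group generated by the congruence subgroups $1+p^n\operatorname{End}\Lambda$ of its vertices. By Schneider and Stuhler [SS], the chain complex with coefficients $\sigma\mapsto\mathcal S_p(Y)^{U_\sigma^{(n)}}$ is a resolution of the subrepresentation generated by the invariants at the vertices.

This subrepresentation is the space of all functions invariant under the scalars $1+p^n\mathbb Z_p$. Indeed, that space is spanned by indicator functions of lattices and of the sets
$$(1+p^n\mathbb Z_p)x+p^k\Lambda=x+p^n\Lambda',\qquad\Lambda'=\mathbb Z_px+p^{k-n}\Lambda .$$
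The last set is stable under $1+p^n\operatorname{End}\Lambda'$.

Take $n=v_p(cN_i)$, form the tensor product of these complexes over $p\in S$, and tensor with the remaining factors. We obtain a resolution $C(c,i)$ of $e_{c,i}\mathcal G\otimes\operatorname{Sym}^{d_i}V$.

Let $C^\flat(c)$ be the complex on the same product of buildings whose coefficients at a cell $\sigma$ are the bounded families in $\prod_iC(c,i)_\sigma$. As $c$ grows, these coefficients exhaust $\mathcal G^\flat$. The buildings are contractible, so $\varinjlim_cC^\flat(c)$ is a resolution of $\mathcal G^\flat$.

The group $P$ has finitely many orbits of cells. It therefore suffices to prove that
$$H_*(P_\sigma,C^\flat(c)_\sigma)\to\prod_iH_*(P_\sigma,C(c,i)_\sigma) \tag{12}$$
is an isomorphism for each cell $\sigma$. Passing to a subgroup of finite index, we may assume that $P_\sigma$ fixes $\sigma$ pointwise.

*The scaling direction.* At $p\in S$ choose a vertex of $\sigma$, represented by a lattice $\Lambda\subset X_p(Y)$. Let $E[a,b]$ be the space of $U_\sigma^{(n)}$-invariant functions supported on $p^a\Lambda$ and invariant under $p^b\Lambda$.

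The restriction of a $U_\sigma^{(n)}$-invariant function to $p^a\Lambda-p^{a+1}\Lambda$ is invariant under $p^{a+n}\Lambda$. Hence, for $b\ge a+n$,
$$E[a,b+1]=E[a,b]+E[a+1,b+1],\qquad E[a,b]\cap E[a+1,b+1]=E[a+1,b].$$
By induction we obtain exact sequences
$$0\to\bigoplus_{-t\le j<t}E[j+1,j+n]\to\bigoplus_{-t\le j\le t}E[j,j+n]\to E[-t,t+n]\to0 .$$
A family is bounded precisely when one value of $t$ serves for all $i$.

Let $t\to\infty$ and take the tensor product over $S$. This resolves the coefficients on both sides of (12) by modules induced from the subgroup $P_\Lambda\subset P_\sigma$ which preserves the chosen lattices. On the left, the inducing modules are the products over $i$ of those on the right. So (12) is an isomorphism provided that $P_\Lambda$ is of type $FP_\infty$.

If $Y=V$, the group $P_\Lambda$ is arithmetic. Let $Y=V/W$, and let $z$ be the scalar $\prod_{p\in S}p$ on $W$. Then $P_\Lambda$ has the normal subgroup generated by $z$ and $\operatorname{Hom}(V/W,W)\cap P$. This subgroup is an ascending HNN extension of a lattice. The quotient is commensurable with the product of $\Gamma(W)/\langle z\rangle$ and an arithmetic group. All these groups are of type $FP_\infty$ [BS], and hence so is $P_\Lambda$. ∎

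**2. Bounded completions.**

**Lemma 4.2.** *Given $S$, $c$ and $\mathcal L$, there are a multiple $c'$ of $c$ and a finite set $\mathcal L'\supset\mathcal L$ with the following property. For every $N$, every $(c,N)$-box $B$ and every $(c',N)$-box $B'\subset B$, the set $\mathcal L'(B')$ contains a completion of $\mathcal L(B)$.*

**Proof.** Suppose not. Take an increasing cofinal sequence $(c_n,\mathcal L_n)$ and counterexamples $N_n$, $B_n\supset B_n'$. Choose $x_n\in B'_n$. Fix a nonprincipal ultrafilter, and let "almost all" refer to it. The set
$$K=\{v\in V:\ \text{for each }e\ge1,\ \ x_n(v)_S\in eN_n\mathbb Z_S\text{ for almost all }n\}$$
is a $\mathbb Q$-subspace of $V$.

For almost all $n$, the set $\mathcal L(B_n)$ equals a fixed set $\mathcal L_*$, none of whose lines lies in $K$. By Lemma 2.2 a), $\mathcal L_*$ has a completion $\mathcal M$ with no line in $K$. Since $\mathcal M$ is finite, $\mathcal M\subset\mathcal L_n(B_n')$ for almost all $n$. This is a contradiction. ∎

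**Proposition 4.3.** *For every family, the map $H_0(GL(V),T_0^\flat)\to H_0(GL(V),T_1^\flat)$ is surjective.*

**Proof.** By Lemma 4.2 and (K), the sequence $0\to T_0^\flat\to\dots\to T_m^\flat\to0$ is exact. So it suffices to show that $H_q(GL(V),T_k^\flat)=0$ for $q\le k-2$.

The module $T_k^\flat$ is induced from the $GL(V')\times GL(V'')$-module $(H_{V'}\otimes A_{V''})^\flat$, where $\dim V''=k$. Fix $S$, $c$ and $\mathcal L$ on the side of $V'$. Form a new index set, consisting of the following data:

- an index $i\in I$;
- a $(c,N_i)$-box $B'$ in $X(V')$;
- a degree $d'\le d_i$;
- an element of a basis of $H_{V'}(\mathcal L(B'))\otimes\operatorname{Sym}^{d'}V'$.

Attach the pair $(N_i,d_i-d')$ to such an index. There are finitely many new indices for each $i$. Hence, as a $GL(V'')$-module, $(H_{V'}\otimes A_{V''})^\flat$ is a filtered union of the modules $A^\flat_{V''}$ for these new families. Proposition 4.1 and the Hochschild–Serre spectral sequence give the required vanishing. ∎

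## 5 Proofs of the results stated in the Introduction

**1. Proof of Theorem 1.3.** Fix $S$. We first prove the following by induction on $m$.

$(*_m)$ *There are $S'\supset S$, $c$ and $\mathcal L$ such that, for all $N$ and $d$, every element of $\mathcal P(N,S)^{\otimes m}$ of weight $m+d$ is the evaluation of an element of*
$$\bigoplus_{(c,N)\text{-boxes }B}H_V(\mathcal L(B))\otimes\operatorname{Sym}^dV .$$
*Here $\mathcal L(B)$ is taken with respect to $S'$.*

For $m=1$ this follows from the definition of $\operatorname{ev}$.

Let $m>1$. Take as $I$ the set of all triples $(N,d,t)$, where $t\in\mathcal P(N,S)^{\otimes m}$ has weight $m+d$. Fix a decomposition of $V$ into a hyperplane and a line. By $(*_{m-1})$ and $(*_1)$, there is an element of $T_1^\flat$ whose component with index $(N,d,t)$ evaluates to $t$.

By Proposition 4.3, this element has the same class in the coinvariants as some $h\in T_0^\flat$. Since $\operatorname{ev}$ is invariant, the components of $h$ have the same evaluations. They are all defined by a single triple $(S',c,\mathcal L)$, and this proves $(*_m)$.

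Now apply Lemma 4.2 to this triple, and then Lemma 2.2 b). Every $t$ becomes a combination of tensors
$$\operatorname{ev}(s(u)\otimes\mathbf 1_{B'}\otimes P).$$
Here $B'$ is a $(c',N)$-box, and $x_{S'}$ is nonzero on every letter of $s(u)$ for all $x\in B'$. There are only finitely many completions inside $\mathcal L'$. So the bases $u$ can be taken from a finite list, independent of $N$ and $d$.

Choose an integer $c''$, independent of $N$, such that for every $u$ in the list the lattice $\Lambda=(c''N)^{-1}\bigoplus\mathbb Zu_j$ satisfies $\Lambda^\vee\subset c'NL^\vee$. Rescaling the basis does not change $s(u)$. Split $B'$ into cosets of $\Lambda^\vee$ and apply Lemma 2.1.

The roots of unity $a_j$ which arise have order dividing a fixed multiple of $N$. The condition on the letters says that all $a_i$ and $a_i/a_j$ are $S'$-regular. ∎

**2. Proof of Theorem 1.1.** Choose $p\in S$. We claim that the primitive elements of $\mathcal A(N,S)$ lie in $\mathcal P(pN,S)$. In weight one this holds by definition.

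Let $k>0$, and let $a\in\mu_N$ have order prime to $p$. By (1),
$$\langle a^p;k\rangle-p^k\langle a;k\rangle=p^k\sum_{1\ne b\in\mu_p}\langle ab;k\rangle\in\mathcal P(pN,S).$$
The permutation $a\mapsto a^p$ has finite order, so $p^k$ is not one of its eigenvalues. Hence $\langle a;k\rangle\in\mathcal P(pN,S)$, which proves the claim.

We now use induction on $m$, for all $S$ at once. The case $m=0$ is trivial. Let $z\in C_m\mathcal A(N,S)$. By Theorem 1.3, it has the same symbol as a combination $y$ of $S'$-regular integrals of depth $m$ and level $c_1N$. Here $S'$ and $c_1$ depend only on $m$ and $S$.

By the coproduct formula, the weight one factors in the iterated coproducts of $I(a;k)$ are combinations of the classes of $1-a_i$ and $1-a_i/a_j$. So $y\in\mathcal A(c_1N,S')$, and
$$z-y\in C_{m-1}\mathcal A(c_1N,S').$$
We can take $c(m,S)=c_1\,c(m-1,S')$. ∎

**3. Proof of Corollary 1.2.** In a) we have $\mathcal U(N,S)=\mathcal U_N$. For b) take $S=\{2\}$.

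For c) put $N'=N\prod_{p\in S}p$. By (1), the space $\mathcal U(N',S)$ contains $(\sigma_p-1)\mathcal U_N$ for each $p\in S$, where $\sigma_p$ is the Frobenius element. Complex conjugation acts trivially on $\mathcal U_N$. So, by the hypothesis, $\mathcal U(N',S)$ contains every nontrivial isotypic component of $\mathcal U_N$ under the Galois group.

The cyclotomic units have finite index in the group of units, so these components span $\mathbb Z[\mu_N]^*\otimes\mathbb Q$. Apply Theorem 1.1 at level $N'$. ∎

**4. Proof of Proposition 1.4.** The obstruction extends a known commutation relation at prime level; compare [G1] and the weight two discussion in [H].

Let $\chi$ be the quadratic character modulo $p$. It is trivial on $-1$ and on all primes dividing $c$. Write $\langle a\rangle=\langle a;0\rangle$, and define two linear forms on $\mathcal U_{cp}$ by
$$v\langle\zeta_p^j\rangle=1,\qquad\sigma\langle\zeta_p^j\rangle=\chi(j)\qquad(p\nmid j).$$
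Both are defined to vanish on $\langle a\rangle$ when the order of $a$ is not $p$. They respect the relations (1), so they are well defined.

Integrals of depth one are primitive. By (2), the antisymmetrized reduced coproduct of $I(a,b;0,0)$ is
$$\langle a\rangle\wedge\langle b\rangle+\langle b\rangle\wedge\langle a/b\rangle+\langle a/b\rangle\wedge\langle a\rangle .$$
The form $v\wedge\sigma$ kills this element in each of the following cases, which are exhaustive.

- If fewer than two of $a,b,a/b$ have order $p$, it kills each term.
- If all three have order $p$, the sum telescopes.
- If exactly two have order $p$, the third equals $1$, and the element itself is zero.

So $v\wedge\sigma$ vanishes on the reduced coproduct of $\mathcal Z_2(\mu_{cp})$.

On the other hand, $\mathcal A(p)$ is cofree. It therefore contains an element of weight two with reduced coproduct
$$\sum_j\langle\zeta_p^j\rangle\otimes\sum_j\chi(j)\langle\zeta_p^j\rangle .$$
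On this element $v\wedge\sigma$ takes the value $(p-1)^2\neq0$. ∎
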